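\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\let\epsilon=\varepsilon
\newcommand{\RR}{{\mathbb R}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\CIc}{{\mathcal C^\infty_{\rm c}}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\one}{{\mathbf 1}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title[Resonances as viscosity limits for $N$-body systems]{Resonances as Viscosity Limits for $N$-Body Systems with Exponentially Decaying Interactions}
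\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the resolvent of an $N$-body Schr\"odinger operator $P$ with exponentially decaying pair potentials continues meromorphically through the continuous spectrum at every energy which is not a threshold. The number of particles is arbitrary, no analyticity or smoothness of the potentials is required, and Coulomb tails may be added. The continuation holds in an explicit region, cut along rays issuing from the eigenvalues and resonances of the subsystems. We then show that the eigenvalues of $P-i\epsilon x^2$ converge to the poles, with multiplicities, as $\epsilon\to0+$.
\end{abstract}

\maketitle

\section{Introduction}\label{s:intro}

The complex absorbing potential (CAP) method computes the resonances of a Hamiltonian $P$ as limits of eigenvalues of $P-i\epsilon x^2$. It comes from quantum chemistry, where $P$ describes several interacting particles; see Riss--Meyer \cite{RiMe}, Seideman--Miller \cite{SeMi} and Jagau et al \cite{Jag}. For two particles, convergence was proved by Zworski \cite{Zw} for compactly supported potentials, by Kameoka--Nakamura \cite{KaNa} for Wigner--von Neumann potentials, and by Xiong \cite{X1,X2} for potentials which are analytic near infinity or exponentially decaying. Kameoka \cite{Ka} treated many-body Stark Hamiltonians with analytic pair potentials. In this paper we prove convergence for $N$-body systems with exponentially decaying interactions.

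For such systems the main difficulty is to show that resonances exist. With two particles one applies Fredholm theory to $\sqrt V(-\Delta-z)^{-1}\sqrt V$. With three or more, $V$ does not decay along the collision planes, while the continued Green function grows exponentially. For potentials which are analytic, at least outside a compact set, the resolvent was continued by Balslev--Combes \cite{BaCo}, Hunziker \cite{Hu} and G\'erard \cite{Ge}. For exponentially decaying potentials without analyticity, Derezi\'nski \cite{De} continued the two-cluster scattering amplitudes below the lowest three-cluster threshold, and Motovilov \cite{Mo} treated three particles using the Faddeev equations. We know of no earlier result of this kind for $N\geq4$ above the three-cluster threshold.

Let $X$ be a Euclidean space and let $X^a$, $a\in\cA$, be finitely many nonzero subspaces which span $X$. We write $x^a$ for the orthogonal projection of $x$ to $X^a$, put $x_a:=x-x^a$, and consider
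\[
P:=-\Delta+\sum_{a\in\cA}V_a(x^a)\quad\text{on }L^2(X).
\]
For $N$ particles, $X$ is the centre of mass frame with the mass metric, $a=(jk)$ runs over pairs, and $x^a$ is proportional to $x_j-x_k$. We assume that each $V_a$ is real and $\Delta_{X^a}$-bounded with relative bound zero, and that
\begin{equation}\label{e:V}
V_a(y)=A_a(y)+W_a(y),\qquad |W_a(y)|\leq Ce^{-2\gamma|y|},\qquad |y|>r_0 .
\end{equation}
Here $\gamma>0$, and $A_a$ is holomorphic in $\{y+iy':|y|>r_0,\ |y'|<|y|\tan\theta_0\}$, $0<\theta_0\leq\pi/4$, and tends to $0$ at infinity uniformly in every smaller cone. The main case is $A_a=0$. In that case, and for Coulomb tails, $\theta_0=\pi/4$.

Our region depends on three more constants. Choose $0\leq\eta<1$ and $\Lambda\geq0$ such that the negative parts of the potentials satisfy
\begin{equation}\label{e:Lambda}
\textstyle\sum_a (V_a)_-\leq-\eta\Delta+\Lambda
\end{equation}
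as quadratic forms. Any $\eta\in(0,1)$ is possible, and so is $\eta=0$ for bounded potentials. Next let
\begin{equation}\label{e:h}
h(y):=\sup\Big\{\sum_{j=1}^m|y_j-y_{j-1}|:\ y_0=y,\ y_j=(y_{j-1})_{a_j},\ a_j\in\cA,\ m\geq 1\Big\}
\end{equation}
be the supremum of the lengths of paths of successive projections onto collision planes, and put $\varrho:=\max_{|y|=1}h(y)$. This number is finite, and $\varrho\leq\frac12N\sqrt{N-1}$ for $N$ equal masses; see \S\ref{s:def}. We fix an energy $E>0$ and an angle $0<\theta<\theta_0$ such that
\begin{equation}\label{e:cond}
\varrho^2(E+\Lambda)\tan^2\theta<\gamma^2(\cos^2\theta\cos2\theta-\eta).
\end{equation}
For every $E$ this holds when $\theta$ is small enough.

A \emph{subsystem} is a subspace $Y$ spanned by some of the $X^a$, possibly $Y=\{0\}$. We put $\cA_Y:=\{a:X^a\subset Y\}$ and $P^Y:=-\Delta_Y+\sum_{a\in\cA_Y}V_a$ on $L^2(Y)$. The \emph{thresholds} of $P$ are the eigenvalues of the operators $P^Y$, $Y\neq X$. The following theorem defines the set of resonances $\Res(P)$ by induction over subsystems, starting from $\Res(P^{\{0\}}):=\{0\}$. Let
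\[
\Sigma:=\bigcup_{Y\neq X}\big(\Res(P^Y)+e^{-2i\theta}[0,\infty)\big),\qquad \Omega:=\{\Re z<E\}\setminus\Sigma .
\]

\begin{thm}\label{t:1}
Assume \eqref{e:V} and \eqref{e:cond}. Then $\Omega$ is open and connected, and it contains every $z$ with $\Re z<E$, $\Im z\geq0$ which is not a threshold. The weighted resolvent
\[
\cG(z):=e^{-\gamma|x|}(P-z)^{-1}e^{-\gamma|x|}:L^2(X)\to L^2(X),\qquad \Im z>0,
\]
continues meromorphically to $\Omega$, with poles of finite rank.
\end{thm}

We let $\Res(P)$ be the set of these poles. The multiplicity $m(z)$ of a resonance is the rank of the residue of $\cG$ at $z$.

Since $E$ is arbitrary, $\cG$ continues across \emph{every} real energy which is not a threshold. In particular, the spectral measure of any $u\in e^{-\gamma|x|}L^2$ has a real analytic density away from thresholds and eigenvalues. Corollary \ref{c:amp} below gives the continuation of two-cluster amplitudes at all non-threshold energies.

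The regularized operator
\[
P_\epsilon:=P-i\epsilon x^2,\qquad\epsilon>0,
\]
has discrete spectrum $\{z_j(\epsilon)\}$. Put
\[
\Omega':=\{\Re z<E\}\setminus\big(\Sigma-ie^{2i\theta}[0,\infty)\big)\subset\Omega .
\]
This is an open set with the same real points as $\Omega$, and $\Omega'=\Omega$ when $\theta=\pi/8$.

\begin{thm}\label{t:2}
Assume \eqref{e:V} and \eqref{e:cond}. Then, uniformly on compact subsets of $\Omega'$ and with agreement of multiplicities,
\[
z_j(\epsilon)\to z_j,\qquad\epsilon\to0+,
\]
where $z_j$ are the resonances of $P$.
\end{thm}

A precise version is given in \S\ref{s:conv}. If the $W_a$ decay faster than any exponential and $\theta_0>\pi/8$, we can take $\theta=\pi/8$ and any $E$. Then both theorems hold in the whole plane, cut along rays of direction $e^{-i\pi/4}$. For two particles $\varrho=1$, and for bounded potentials \eqref{e:cond} recovers the strip $\Im\sqrt z>-\gamma$ of \cite{X2} asymptotically as $\Re z\to\infty$. At bounded energies our region is smaller than that strip, and we do not claim that it is optimal for $N\geq3$.

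To prove the theorems we cut off each $W_a$ at radius $k$. The truncated operator can be restricted to a complex contour which is real in the $X^a$ direction for $|x^a|\leq k$. Such contours go back to G\'erard \cite{Ge}, who used the vector field of Graf \cite{Gr}, and our convex construction is related to that of Yafaev \cite{Ya}. The new point is that the contours for $k$ and $k+1$ can be kept a bounded distance apart, and that passing from one to the other multiplies the resolvent norm by at most $e^{2\kappa}$, where $\kappa<\gamma$ by \eqref{e:cond}. The next shell of the potential has size $e^{-2\gamma k}$, so we can let $k\to\infty$, uniformly in $\epsilon$. The use of an auxiliary potential to obtain a Fredholm problem is similar to \cite{Ka}, and the final counting argument follows \cite{Zw,X2}.

\medskip
\noindent{\bf Notation.} Unmarked norms are $L^2$ norms or operator norms on $L^2$. We write $\one_r$ for multiplication by the indicator function of $\{|x|\leq r\}$, and $\zeta^2:=\sum\zeta_j^2$ for complex vectors. We put $t:=\tan\theta<1$ and $c_\theta:=\cos^2\theta\cos2\theta$. The indices $k,r,r'$ are positive integers.

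\section{Complex deformations}\label{s:def}

The finiteness of $h$ is a special case of a theorem of G\"unt\"urk--Thao \cite{GuTh}. We include a short proof.

\begin{lem}\label{l:h}
The function $h$ is a finite seminorm, and $h(y)\geq h(y_a)+|y^a|$ for all $a\in\cA$.
\end{lem}

\begin{proof}
We show that a path as in \eqref{e:h} has length at most $C(|y_0|^2-|y_m|^2)^{1/2}$, by induction on the dimension of the span $Y$ of the subspaces which it uses. The component orthogonal to $Y$ does not move, so we may assume $y_0\in Y$. Cut the path into consecutive blocks, each as short as possible with its subspaces spanning $Y$, and a remainder to which the induction hypothesis applies.

Consider a block from $y$ to $y'$, of length $l$. Applying the hypothesis to all steps but the last, and Pythagoras' theorem to the last, gives $l\leq C(|y|^2-|y'|^2)^{1/2}$. If $X^a$ is used in the block, then some point of the block is orthogonal to $X^a$, so $|y^a|\leq l$. Hence $|y|\leq Cl$, and $|y'|^2\leq(1-c)|y|^2$ for some $c>0$. Summing a geometric series, the whole path has length at most $C|y_0|$. Since there is at least one block, $c|y_0|^2\leq|y_0|^2-|y_m|^2$. This closes the induction.

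For a fixed sequence $a_j$ the length is a seminorm of $y_0$, so $h$ is a seminorm. The inequality follows by putting one more step at the beginning of a path.
\end{proof}

For $N$ equal masses, $|x^{(jk)}|=|x_j-x_k|/\sqrt2$ in suitable units. By the triangle inequality $\sum_a|x^a|$ decreases by at least $|x^b|$ when $x$ is replaced by $x_b$. Thus $h(x)\leq\sum_a|x^a|\leq\frac12N\sqrt{N-1}\,|x|$, as stated in \S\ref{s:intro}.

For a subsystem $Y$ we define $h_Y$ by \eqref{e:h} with $\cA_Y$ in place of $\cA$. Then $h_Y\leq h$, $h_Y(x)$ depends only on the projection $x^Y$ of $x$ to $Y$, and Lemma \ref{l:h} holds for $h_Y$ and $a\in\cA_Y$.

By \eqref{e:cond} we can fix $\beta,\kappa>0$ with
\begin{equation}\label{e:kappa}
\beta^2>\frac{E+\Lambda}{c_\theta-\eta},\qquad t\varrho\beta<\kappa<\gamma .
\end{equation}
We also fix a small $\delta>0$, subject to finitely many conditions which appear in Lemma \ref{l:basic} and Proposition \ref{p:step}. Finally we fix an even function $0\leq\varphi\in\CIc(X)$ with $\int\varphi=1$ and $\int|\nabla\varphi|\leq\delta$, and an integer $\ell$ with $\supp\varphi\subset\{|x|\leq\ell-1\}$. For a subsystem $Y$ we keep all these constants, and we replace $\varphi$ by its integral over $Y^\perp$, which has the same properties. Note that \eqref{e:Lambda} passes to subsystems.

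We call a smooth map $v:X\to X$ a \emph{field} if $v(0)=0$, $Dv$ is symmetric, $0\leq Dv\leq I$, $|D^2v|\leq\delta$, and $v(x)-x$ is bounded with all its derivatives. A field has \emph{depth} $k$ if
\[
v(x)^a=0\quad\text{whenever }|x^a|\leq k+1,\quad a\in\cA .
\]
Both conditions are preserved by convex combinations. Two fields are \emph{adjacent} if $|v-v'|\leq\varrho$ and $|Dv-Dv'|\leq\varrho\delta$ everywhere.

For a seminorm $g$ on $X$ let $w_g(x)$ be the minimizer of $y\mapsto\frac12|x-y|^2+g(y)$, and put $v[g]:=\varphi*w_g$.

\begin{lem}\label{l:fields}
The map $v[g]$ is a field. It has depth $k$ if $g(y)\geq g(y_a)+(k+\ell)|y^a|$ for all $y$ and $a$. If $g'$ is a seminorm with $g'(y)\leq\varrho|y|$, then $v[g]$ and $v[g+g']$ are adjacent.
\end{lem}

\begin{proof}
The proximal map $w_g$ is odd, and by Moreau \cite{Mor} it is $1$-Lipschitz and is the gradient of a convex function. Let $w=w_g(x)$ and $w'=w_{g+g'}(x)$. Then $x-w\in\partial g(w)$ and $x-w'-\xi\in\partial g(w')$ for some $\xi\in\partial g'(w')$. Monotonicity of $\partial g$ gives $|w-w'|^2\leq\xi\cdot(w-w')$, so
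\[
|w_g(x)-w_{g+g'}(x)|\leq\max_{|y|=1}g'(y).
\]
In particular $w_g(x)-x$ is bounded, since $w_0(x)=x$. Convolving with $\varphi$ proves the first and the third statements.

Under the hypothesis of the second statement, and for $|x^a|\leq k+\ell$, replacing $y$ by $y_a$ lowers $\frac12|x-y|^2+g(y)$ by at least $\frac12|y^a|^2$. So $w_g(x)^a=0$ there, and $v[g](x)^a=0$ for $|x^a|\leq k+1$.
\end{proof}

Our basic sequence of fields is
\[
v_k:=v[(k+\ell)h].
\]
By Lemmas \ref{l:h} and \ref{l:fields}, $v_k$ has depth $k$ and is adjacent to $v_{k+1}$.

Let $v$ be a field of depth $k$. We parametrize a contour by $f(x):=x+itv(x)$ and put
\[
J:=Df=I+itDv,\qquad\partial^v_j:=(J^{-1}\nabla)_j,\qquad\Delta_v:=\textstyle\sum_j(\partial_j^v)^2,
\]
so that $\partial_j^vf_m=\delta_{jm}$. Since $v$ is $1$-Lipschitz and $v(x_a)^a=0$, we have $|v(x)^a|\leq|x^a|$. For $k>r_0$ we can therefore define the truncated and deformed potentials
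\[
V_a^{k,v}(x):=\begin{cases}V_a(x^a),&|x^a|\leq k,\\ A_a(f(x)^a),&|x^a|>k.\end{cases}
\]
We always take $k$ so large that the values in the second line have modulus at most $\delta$. As the $X^a$ span $X$, we have $f(x)=x$ for $|x|\leq k+1$. From $|v|\leq|x|$ and $x\cdot v\geq0$ we also get
\begin{equation}\label{e:f2}
\Re f^2\geq(1-t^2)|x|^2,\qquad\Im f^2=2t\,x\cdot v\geq0,\qquad|f^2|\leq2|x|^2 .
\end{equation}

We will need an auxiliary potential. Put $M:=2(E+\Lambda+2)/\cos2\theta$ and, for $L\geq1$,
\[
K_L^v:=Me^{-2i\theta}q\big(e^{-2i\theta}f^2/L^2\big),\qquad q(w):=(1+w)^{-1}e^{-\delta w/M}.
\]
By \eqref{e:f2}, the argument $w$ of $q$ satisfies $\Re w\geq c|x|^2/L^2$. For $\Re w\geq0$ we have $|q(w)-(1+w)^{-1}|\leq\delta/M$. Moreover $e^{-2i\theta}(1+w)^{-1}=(e^{2i\theta}+f^2/L^2)^{-1}$ has positive real part. Hence, uniformly in $v$ and $L$,
\begin{equation}\label{e:KL}
\Re K_L^v\geq-\delta,\qquad|K_L^v|\leq Me^{-c|x|^2/L^2}.
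\end{equation}

The deformed operators are
\begin{equation}\label{e:Q}
Q=Q(k,v):=-\Delta_v+\sum_aV_a^{k,v}-i\epsilon f^2+K,\qquad0\leq\epsilon\leq1 .
\end{equation}
Here either $K=K_L^v$, or $K$ is a fixed bounded function supported in $\{|x|\leq k\}$ with $\Re K\geq-\delta$. We define $Q$ by its quadratic form on $\cH$, where $\cH:=H^1$ for $\epsilon=0$ and $\cH:=H^1\cap\langle x\rangle^{-1}L^2$ for $\epsilon>0$.

\begin{lem}\label{l:basic}
The operator $Q$ is m-sectorial, $\CIc$ is a core for $Q$ and for $Q^*$, and
\begin{equation}\label{e:ell}
\|(Q-z)^{-1}\|\leq(-\Re z-\Lambda-1)^{-1},\qquad\Re z<-\Lambda-1 .
\end{equation}
There is $C_0$, independent of $k,v,\epsilon,K$, such that
\begin{equation}\label{e:grad}
\|\nabla u\|\leq\beta\big(\|u\|+C_0\|(Q-z)u\|\big),\qquad\Re z\leq E,\quad u\in D(Q).
\end{equation}
The same estimate holds for $(Q-z)^*$.
\end{lem}

\begin{proof}
We have $\Delta_v=\nabla\cdot J^{-2}\nabla+\mathcal O(\delta)\cdot\nabla$. The Hermitian part of $J^{-2}$ is at least $\min_{0\leq\mu\leq1}\Re(1+it\mu)^{-2}=c_\theta$. Also $\Re V_a^{k,v}\geq-(V_a)_--\delta$. So \eqref{e:Lambda} and \eqref{e:f2} give
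\[
\Re\langle Qu,u\rangle\geq(c_\theta-\eta-C\delta)\|\nabla u\|^2-(\Lambda+C\delta)\|u\|^2+2\epsilon t\langle(x\cdot v)u,u\rangle,
\]
where $C$ depends only on $\dim X$ and $\#\cA$. The last term is nonnegative, and $x\cdot v=|x|^2+\mathcal O_v(|x|)$. For small $\delta$ the form is therefore closed and sectorial on $\cH$, and \eqref{e:ell} holds. By \eqref{e:kappa} we also obtain
$\|\nabla u\|^2\leq\beta^2(\|u\|^2+2C_0\|u\|\|(Q-z)u\|)$, which gives \eqref{e:grad}.

If $u\in D(Q)$ and $\chi\in\CIc$ equals $1$ near $0$, then $\chi(x/R)u\to u$ in the graph norm, because $[Q,\chi(\cdot/R)]=\mathcal O(1/R):H^1\to L^2$. Compactly supported elements of $D(Q)$ lie in $H^2$, since $\Delta_v$ is uniformly elliptic and the $V_a$ have relative bound zero. Mollifying shows that $\CIc$ is a core. The adjoint is treated in the same way.
\end{proof}

The operator $P_\epsilon$, $\epsilon>0$, is likewise defined by its form on $\cH$. Then $e^{i\pi/4}P_\epsilon$ is m-sectorial with compact resolvent, and $\CIc$ is a core by the same argument. We put $P_0:=P$. Considering the numerical range shows that \eqref{e:ell} holds for $P_\epsilon+K$ whenever $K$ is bounded and $\Re K\geq-\delta$.

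\section{Resolvent estimates for the deformed operators}\label{s:est}

Throughout this section $\Re z\leq E$. For a bounded operator $T$ we write
\[
\cN(T):=\|T\|+C_0,
\]
with $C_0$ from \eqref{e:grad}. We first move the contour, keeping the truncation fixed.

\begin{prop}\label{p:step}
Let $v,v'$ be adjacent fields of depth $k$. If $R=(Q(k,v)-z)^{-1}$ exists, then so does $R'=(Q(k,v')-z)^{-1}$, and
\begin{equation}\label{e:step1}
\cN(R')\leq e^{2\kappa}\cN(R).
\end{equation}
Moreover, for $r\leq k$,
\begin{equation}\label{e:step2}
\cN(R'\one_r)\leq e^\kappa\cN(R\one_r),\qquad\cN(\one_rR')\leq e^\kappa\cN(\one_rR),\qquad\one_rR'\one_r=\one_rR\one_r .
\end{equation}
\end{prop}

\begin{proof}
Let $Q_\sigma$ be the operator for the field $(1-\sigma)v+\sigma v'$, $0\leq\sigma\leq1$. Dots denote derivatives in $\sigma$, which we often omit from the notation. The forms $\mathfrak q_\sigma$ of $Q_\sigma$ are a $C^1$ family of bounded forms on $\cH$. Put
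\[
B:=\textstyle\sum_j\dot f_j\partial_j^v=b\cdot\nabla,\qquad b:=itJ^{-1}(v'-v).
\]
Then $Bf=\dot f$, $|b|\leq t\varrho$ and $|\operatorname{div}b|\leq C\delta$. By \eqref{e:grad} and \eqref{e:kappa}, for small $\delta$,
\begin{equation}\label{e:B}
\begin{split}
\|Bu\|&\leq\kappa\big(\|u\|+C_0\|(Q_\sigma-z)u\|\big),\\
\|B^*u\|&\leq\kappa\big(\|u\|+C_0\|(Q_\sigma-z)^*u\|\big).
\end{split}
\end{equation}

We claim that $\dot Q=[B,Q]$, in the sense that
\begin{equation}\label{e:Lax}
\dot{\mathfrak q}(u,u')=\langle(Q-z)u,B^*u'\rangle-\langle Bu,(Q-z)^*u'\rangle,\qquad u,u'\in\CIc .
\end{equation}
We check this term by term.

The vector fields $\dot\partial_j^v$ and $[B,\partial_j^v]$ both send $f_m$ to $-\partial_j^v\dot f_m$, so they coincide. Hence $\dot\Delta_v=[B,\Delta_v]$. If $F$ is holomorphic, then $\partial_\sigma F(f)=B(F(f))$. This covers $f^2$, $K_L^v$, and $V_a^{k,v}$ in the region $|x^a|>k$.

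In the region $|x^a|<k+1$, the potential $V_a^{k,v}$ is a function of $x^a$ which does not depend on $\sigma$. There the $X^a$ components of $v$ and $v'$ vanish identically, so $(J\xi)^a=\xi^a$ for all $\xi$, and $b^a=0$. Thus $B$ only differentiates in directions orthogonal to $X^a$, and it commutes with $V_a^{k,v}$. No regularity of $V_a$ is needed for this. Finally $b=0$ for $|x|\leq k+1$, so $B$ commutes with a fixed $K$ supported in $\{|x|\leq k\}$. This proves \eqref{e:Lax}.

By Lemma \ref{l:basic}, \eqref{e:Lax} extends to $u\in D(Q)$ and $u'\in D(Q^*)$. The set of $\sigma$ for which $R_\sigma=(Q_\sigma-z)^{-1}$ exists is open, and there $R_\sigma$ is $C^1$ with $\langle\dot Ru,u'\rangle=-\dot{\mathfrak q}(Ru,R^*u')$. Hence
\[
\dot R=BR-(B^*R^*)^*.
\]
By \eqref{e:B} each term has norm at most $\kappa\cN(R)$. Gronwall's inequality gives $\cN(R_\sigma)\leq e^{2\kappa\sigma}\cN(R_0)$ as long as $R_\sigma$ exists. For $z_1\ll0$ the operators $I-(z-z_1)(Q_\sigma-z_1)^{-1}$ are norm continuous in $\sigma$, with inverses $I+(z-z_1)R_\sigma$. The bound therefore prevents a first loss of invertibility, and \eqref{e:step1} follows.

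For $r\leq k$ we have $\one_rB=\one_rB^*=0$. Thus $\dot R\one_r=BR\one_r$, which has norm at most $\kappa\cN(R\one_r)$ by \eqref{e:B}. Similarly $\|\one_r\dot R\|\leq\kappa\cN(\one_rR)$, and $\one_r\dot R\one_r=0$. This gives \eqref{e:step2}.
\end{proof}

We now restore the exponentially small tails, one shell at a time.

\begin{prop}\label{p:chain}
For every $M_0$ there is $k(M_0)$, independent of $z$, $\epsilon$, $K$ and the fields, with the following property. Let $\tilde v_k$, $k\geq k_0\geq k(M_0)$, be fields such that $\tilde v_k$ has depth $k$ and is adjacent to $\tilde v_{k+1}$. Write $R_k:=(Q(k,\tilde v_k)-z)^{-1}$, and suppose that $R_{k_0}$ exists and $\cN(R_{k_0})\leq M_0e^{2\kappa k_0}$. Then all $R_k$ exist, and
\begin{equation}\label{e:ch1}
\cN(R_k)\leq2M_0e^{2\kappa k},\qquad k\geq k_0 .
\end{equation}
Moreover, for $k\geq r,r'\geq k_0$, with $C=C(M_0)$,
\begin{gather}
\|R_k\one_r\|+\|\one_rR_k\|\leq Ce^{\kappa(k+r)},\label{e:ch2}\\
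\|\one_{r'}(R_{k+1}-R_k)\one_r\|\leq Ce^{\kappa(r+r')}e^{-2(\gamma-\kappa)k}.\label{e:ch3}
\end{gather}
In particular $\one_{r'}R_k\one_r$ converges in norm as $k\to\infty$, and the limit has norm at most $Ce^{\kappa(r+r')}$.
\end{prop}

\begin{proof}
Suppose that $R_k$ exists. By Proposition \ref{p:step}, so does $R_k':=(Q(k,\tilde v_{k+1})-z)^{-1}$, and $\cN(R_k')\leq e^{2\kappa}\cN(R_k)$. The difference
\[
D_k:=Q(k+1,\tilde v_{k+1})-Q(k,\tilde v_{k+1})=\sum_a\one_{\{k<|x^a|\leq k+1\}}W_a(x^a)
\]
satisfies $\|D_k\|\leq C_1e^{-2\gamma k}$. By a Neumann series, $R_{k+1}$ exists and
\[
\cN(R_{k+1})^{-1}\geq\cN(R_k')^{-1}-\|D_k\|,
\]
provided that the right side is positive. For $\mu_k:=e^{2\kappa k}/\cN(R_k)$ this gives
\[
\mu_{k+1}\geq\mu_k-C_1e^{2\kappa}e^{-2(\gamma-\kappa)k}.
\]
Choose $k(M_0)$ so that the subtracted terms, summed over $k\geq k(M_0)$, are less than $1/(2M_0)$. Then $\mu_k\geq1/(2M_0)$ by induction, which is \eqref{e:ch1}.

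Next, $R_{k+1}=(I-R_{k+1}D_k)R_k'=R_k'(I-D_kR_{k+1})$. With \eqref{e:step2} and \eqref{e:ch1} we get
\[
\cN(R_{k+1}\one_r)\leq\big(1+Ce^{-2(\gamma-\kappa)k}\big)e^\kappa\cN(R_k\one_r),\qquad k\geq r,
\]
and the same for $\one_rR_k$. Starting from \eqref{e:ch1} at $k=r$, we obtain \eqref{e:ch2}. By the last identity in \eqref{e:step2},
\[
\one_{r'}(R_{k+1}-R_k)\one_r=-\one_{r'}R_{k+1}D_kR_k'\one_r,
\]
and \eqref{e:ch3} follows from \eqref{e:ch2} and \eqref{e:step2}. To bound the limit, we use \eqref{e:ch2} at $k=\max(r,r')$ and sum \eqref{e:ch3}.
\end{proof}

\noindent{\bf Remark.} When $K=0$, the proofs of Lemma \ref{l:basic}, \eqref{e:step1} and \eqref{e:ch1} do not use that the $X^a$ span $X$. These results therefore remain true if $\cA$ is replaced by $\cA_Y$, both in \eqref{e:Q} and in the definition of depth.

\section{Meromorphic continuation}\label{s:mer}

For a subsystem $Y$ we define the following operators on $L^2(X)$:
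\[
H_{Y,k}:=-\Delta_{v_k}+\sum_{a\in\cA_Y}V_a^{k,v_k},\qquad H_k:=H_{X,k}.
\]
We prove Theorem \ref{t:1} together with a resolvent bound, which is needed for the induction.

\begin{prop}\label{p:ind}
The conclusions of Theorem \ref{t:1} hold, and $\Res(P)\subset\{\Re z\geq-\Lambda,\ \Im z\leq0\}$. A real point of $\Omega$ is a resonance if and only if it is an eigenvalue of $P$. For every compact $Z\subset\Omega\setminus\Res(P)$ there is $C$ such that, for large $k$,
\begin{equation}\label{e:ind}
\|(H_k-z)^{-1}\|\leq Ce^{2\kappa k},\qquad z\in Z .
\end{equation}
\end{prop}

For $X=\{0\}$ we have $P=H_k=0$, and there is nothing to prove. We now assume the proposition for all subsystems $Y\neq X$. We write $\Sigma^Y$, $\Omega^Y$, $v_k^Y$, $H_k^Y$ for the corresponding objects of the system $P^Y$ on $L^2(Y)$.

We begin with the properties of $\Omega$ and $\Omega'$. By the induction hypothesis $\Sigma\subset\{\Re z\geq-\Lambda,\ \Im z\leq0\}$, and the real points of $\Sigma$ are thresholds. In $\{\Re z<E\}$, the set $\Res(P^Y)$ can accumulate only on $\Sigma^Y\subset\Sigma$. The directions $e^{-2i\theta}$ and $-ie^{2i\theta}$ have positive real parts and negative imaginary parts. It follows that $\Omega$ and $\Omega'$ are open and have the same real points. Both sets are invariant under $z\mapsto z-se^{-2i\theta}$, $s\geq0$, and contain $\{\Re z<-\Lambda\}$. So they are connected.

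\begin{lem}\label{l:cluster}
Let $Y\neq X$ and let $Z\subset\Omega$ be compact. Then $\|(H_{Y,k}-z)^{-1}\|\leq Ce^{2\kappa k}$ for $z\in Z$ and large $k$.
\end{lem}

\begin{proof}
We use the Remark in \S\ref{s:est}, so depth refers to $\cA_Y$. Consider first the product field
\[
v[(k+\ell)h_Y](x)=v_k^Y(x^Y)+(x-x^Y).
\]
The corresponding operator is $H_k^Y-(1+it)^{-2}\Delta_{Y^\perp}$, and $(1+it)^{-2}=e^{-2i\theta}\cos^2\theta$. By the Fourier transform in $Y^\perp$, its resolvent at $z$ has norm at most
\[
\sup_{s\geq0}\|(H_k^Y-z+se^{-2i\theta})^{-1}\|.
\]
The points $z-se^{-2i\theta}$ lie in $\Omega\subset\Omega^Y\setminus\Res(P^Y)$. Those with real part at least $-\Lambda-2$ form a compact set, on which we use \eqref{e:ind} for $Y$. For the others we use \eqref{e:ell}. So the resolvent $R$ for the product field satisfies $\cN(R)\leq M_0e^{2\kappa k}$ for some $M_0$, all $z\in Z$ and all large $k$.

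Fix one such $k_0\geq k(M_0)$ and put $m:=k_0+\ell$. By Lemma \ref{l:fields}, Proposition \ref{p:chain} applies to
\[
\tilde v_k:=v[mh_Y+(k-k_0)h],\qquad k\geq k_0,
\]
and gives the bound $2M_0e^{2\kappa k}$ for these fields. We pass from $\tilde v_k$ to $v_k=v[mh+(k-k_0)h]$ by adding $h$ to the seminorm $m$ times and then removing $h_Y$ from it $m$ times. These are $2m$ steps between adjacent fields of depth $k$. By \eqref{e:step1} they cost a factor $e^{4\kappa m}$, which does not depend on $k$.
\end{proof}

The next lemma starts the iteration for the full system. We treat $\epsilon=0$ and $\epsilon>0$ together.

\begin{lem}\label{l:start}
Let $U\Subset\Omega$. There are $M_0$, $r\geq k(M_0)$, and a bounded function $K$ supported in $\{|x|\leq r\}$ with $\Re K\geq-\delta$, such that for $\epsilon=0$
\[
\cN\big((Q(r,v_r)-z)^{-1}\big)\leq M_0e^{2\kappa r},\qquad z\in U .
\]
If $U\Subset\Omega'$, they can be chosen so that this holds for all $\epsilon\in[0,\epsilon_0]$, for some $\epsilon_0>0$.
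\end{lem}

\begin{proof}
1. Let $\hat Z$ be the set of points $\zeta=z-se^{-2i\theta}+is'e^{2i\theta}$ with $z\in\overline U$ and $s,s'\geq0$. In the first case of the lemma we only allow $s'=0$. Then $\hat Z$ is a closed subset of $\Omega$, and $s'+|\zeta|\leq C(1+|\Re\zeta|)$. By Lemma \ref{l:cluster} and \eqref{e:ell} there is $M_1\geq1$ such that, for all large $k$ and all $\zeta\in\hat Z$,
\begin{equation}\label{e:loc}
\|(H_{Y,k}-\zeta)^{-1}\|\leq\frac{M_1e^{2\kappa k}}{1+|\zeta|}\qquad\text{if }Y\neq X\text{ or }\Re\zeta\leq-\Lambda-2 .
\end{equation}
Put $M_2:=5M_1+C_0$ and fix such a $k\geq k(M_2)$. Let $Q=Q(k,v_k)$ with $K=K_L^{v_k}$. We will show that, for large $L$ and small $\epsilon$,
\begin{equation}\label{e:goal}
\|(Q-z)^{-1}\|\leq5M_1e^{2\kappa k},\qquad z\in U .
\end{equation}

2. For $d>k$ take a partition of unity $\sum_y\chi_y^2=1$, where $\chi_y(x)=\chi((x-y)/d)$, $\chi\in\CIc$ is real, and $y\in d\mathbb Z^{\dim X}$ in orthonormal coordinates. Let $Y(y)$ be the span of those $X^a$ for which $|x^a|\leq d$ somewhere on $\supp\chi_y$. Put
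\[
s_y:=|y|^2/\cos^2\theta,\qquad\zeta_y:=z-Me^{-2i\theta}q(s_y/L^2)+i\epsilon e^{2i\theta}s_y\in\hat Z .
\]
If $Y(y)=X$, then $|y|\leq Cd$. For $L\gg d$ we then have $q(s_y/L^2)\geq1/2$, and so $\Re\zeta_y\leq-\Lambda-2$ by the choice of $M$. Thus \eqref{e:loc} applies to $H_{Y(y),k}-\zeta_y$ for every $y$.

On $\supp\chi_y$ we write
\[
Q-z=H_{Y(y),k}-\zeta_y+e_y,
\]
where $e_y$ is a function with three contributions. First, the potentials with $a\notin\cA_{Y(y)}$ are evaluated where $|x^a|>d$, so they are $o(1)$ as $d\to\infty$. For the other two, note that $f(x)-(1+it)x$ is bounded, so that
\[
e^{-2i\theta}f(x)^2=s_y+\mathcal O_{k,d}(1+|y|)\quad\text{on }\supp\chi_y .
\]
Since $|q'(w)|\leq C/(1+\Re w)$ for $\Re w\geq0$, the contribution of $K_L^{v_k}$ is at most $C_{k,d}(1+|y|)/(L^2+|y|^2)\leq C_{k,d}/L$. The contribution of $-i\epsilon f^2$ is at most $C_{k,d}\,\epsilon(1+|y|)\leq C_{k,d}\sqrt\epsilon(1+|\zeta_y|)$. Altogether, uniformly in $y$,
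\[
|e_y|\leq\big(o_{d\to\infty}(1)+C_{k,d}(L^{-1}+\sqrt\epsilon)\big)(1+|\zeta_y|).
\]

3. Take $d$ large, and then $L$ large and $\epsilon_0$ small, so that $M_1e^{2\kappa k}|e_y|\leq\frac12(1+|\zeta_y|)$. For $u\in\CIc$, \eqref{e:loc} then gives $\|\chi_yu\|\leq2M_1e^{2\kappa k}\|(Q-z)\chi_yu\|$. Summing the squares,
\[
\|u\|\leq2M_1e^{2\kappa k}\big(\|(Q-z)u\|+Cd^{-1}\|u\|_{H^1}\big).
\]
The constants here and in \eqref{e:grad} do not depend on $d$, $L$ or $\epsilon$. If $d$ was chosen large enough, \eqref{e:grad} therefore yields $\|u\|\leq5M_1e^{2\kappa k}\|(Q-z)u\|$. The same argument applies to the adjoint. Since $\CIc$ is a core for both operators, \eqref{e:goal} follows.

4. We now keep $L$ and $\epsilon_0$ fixed. By \eqref{e:goal} and Proposition \ref{p:chain}, with the auxiliary potentials $K_L^{v_r}$,
\[
\cN\big((Q(r,v_r)-z)^{-1}\big)\leq2M_2e^{2\kappa r},\qquad r\geq k .
\]
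Put $M_0:=4M_2$. By the Gaussian bound in \eqref{e:KL} we can choose $r\geq\max(k,k(M_0))$ so large that
$2M_2e^{2\kappa r}\sup_{|x|>r}|K_L^{v_r}|\leq1/2$. Replacing $K_L^{v_r}$ by $K:=\one_rK_L^{v_r}$ then at most doubles the bound.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:ind}]
Let $U$ be a connected open set which meets $\{\Re z<-\Lambda-2\}$. We take either $U\Subset\Omega$ and $\epsilon=0$, or $U\Subset\Omega'$ and $0\leq\epsilon\leq\epsilon_0$. Such sets exhaust $\Omega$ and $\Omega'$. With $K$ and $r$ from Lemma \ref{l:start}, Proposition \ref{p:chain} applies to $R_k=(Q(k,v_k)-z)^{-1}$, $k\geq r$, uniformly in $z\in U$ and $\epsilon$.

Put $\omega_r:=\one_r$ and $\omega_j:=\one_j-\one_{j-1}$ for $j>r$, and define
\begin{equation}\label{e:G}
G_\epsilon(z):=\sum_{j,j'\geq r}e^{-\gamma|x|}\Big(\lim_{k\to\infty}\omega_{j'}R_k\omega_j\Big)e^{-\gamma|x|}.
\end{equation}
The terms have norms $\mathcal O(e^{-(\gamma-\kappa)(j+j')})$, and each $\omega_{j'}R_k\omega_j$ is compact and holomorphic in $z$. So $G_\epsilon$ is a holomorphic family of compact operators on $U$, bounded uniformly in $\epsilon$.

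Let $\Re z<-\Lambda-2$. Then $\|R_k\|\leq1$. If $u\in\CIc$, then $Q(k,v_k)u=(P_\epsilon+K)u$ for large $k$. As $\CIc$ is a core for $P_\epsilon$, it follows that $R_k\to(P_\epsilon+K-z)^{-1}$ strongly. Hence
\begin{equation}\label{e:Gid}
G_\epsilon(z)=e^{-\gamma|x|}(P_\epsilon+K-z)^{-1}e^{-\gamma|x|},\qquad z\in U,\ \Re z<-\Lambda-2 .
\end{equation}
Put $\hat K:=e^{2\gamma|x|}K$ and
\[
T_\epsilon(z):=I-\hat KG_\epsilon(z).
\]
For $z$ as in \eqref{e:Gid}, the resolvent identity shows that $T_\epsilon(z)$ is invertible, and that $\cG_\epsilon(z):=e^{-\gamma|x|}(P_\epsilon-z)^{-1}e^{-\gamma|x|}$ satisfies
\begin{equation}\label{e:BS}
\cG_\epsilon=G_\epsilon T_\epsilon^{-1},\qquad T_\epsilon^{-1}=I+\hat K\cG_\epsilon .
\end{equation}
By the analytic Fredholm theorem \cite[Appendix C]{DyZw}, $T_\epsilon^{-1}$ is meromorphic on $U$ with poles of finite rank. So \eqref{e:BS} continues $\cG_\epsilon$ to $U$, with the same poles as $T_\epsilon^{-1}$.

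Now let $\epsilon=0$. The continuations for increasing $U$ agree, and they define $\cG=\cG_0$ on $\Omega$. It equals the weighted resolvent on the connected set of all $z\in\Omega$ with $\Im z>0$ or $\Re z<-\Lambda$, so there are no poles in that set. For real $z_0\in\Omega$ the spectral theorem shows that $\cG$ has at most a simple pole at $z_0$, with residue $-e^{-\gamma|x|}\one_{\{z_0\}}(P)e^{-\gamma|x|}$. So $z_0$ is a pole exactly when it is an eigenvalue.

It remains to prove \eqref{e:ind}. Choose $U\supset Z$. The operator $T_0(z)$ is invertible for $z\in Z$. It is block triangular for the splitting $L^2(|x|\leq r)\oplus L^2(|x|>r)$, and its second diagonal block is $I$. So its first diagonal block is invertible. After conjugation by $e^{\gamma|x|}$, that block is the norm limit of
\[
S_k:=I-K\one_rR_k\one_r\quad\text{on }L^2(|x|\leq r),
\]
uniformly on $Z$. Thus $S_k^{-1}$ is bounded uniformly for large $k$. Since $H_k=Q(k,v_k)-K$,
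\[
(H_k-z)^{-1}=R_k+R_k\one_rS_k^{-1}K\one_rR_k .
\]
By \eqref{e:ch1} and \eqref{e:ch2} both terms are $\mathcal O(e^{2\kappa k})$. This completes the induction, and with it the proof of Theorem \ref{t:1}.
\end{proof}

As an application we extend the continuation of amplitudes in \cite{De} past the three-cluster threshold. Suppose that $|V_a(y)|\leq Ce^{-2\gamma|y|}$ for all $y$. A \emph{two-cluster channel} consists of a subsystem $Y\neq X$ with $Y+X^a=X$ for all $a\notin\cA_Y$, and a real eigenfunction $\psi$ of $P^Y$ whose eigenvalue $\tau$ is not a threshold of $P^Y$. For a unit vector $\omega\in Y^\perp$ put
\[
\Phi(z,\omega):=\psi(x^Y)e^{i\sqrt{z-\tau}\,\omega\cdot x},\qquad I_Y:=\textstyle\sum_{a\notin\cA_Y}V_a .
\]
Up to an explicit factor, the amplitude between two such channels is the boundary value from $\Im z>0$ of
\begin{equation}\label{e:amp}
\int\Phi'(z,-\omega')\big(I_Y-I_{Y'}(P-z)^{-1}I_Y\big)\Phi(z,\omega)\,dx .
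\end{equation}

\begin{cor}\label{c:amp}
The amplitude \eqref{e:amp} continues meromorphically across every energy $E_0>\max(\tau,\tau')$ which is not a threshold.
\end{cor}

\begin{proof}
By Froese--Herbst \cite{FrHe}, $e^{c|x^Y|}\psi\in L^2(Y)$ for some $c>0$. Also $|x|\leq C(|x^Y|+|x^a|)$ for $a\notin\cA_Y$. So there is $0<\gamma'\leq\gamma$ such that $I_Y\Phi$ and $I_{Y'}\Phi'$ are holomorphic near $E_0$ with values in $e^{-\gamma'|x|}L^2$, and $\Phi'$ is holomorphic with values in $e^{\gamma'|x|}L^2$. Now apply Theorem \ref{t:1} with $\gamma'$ in place of $\gamma$, $E>\max(E_0,0)$ and small $\theta$.
\end{proof}

\section{Eigenvalues of the regularized operator}\label{s:eig}

Let $U\Subset\Omega'$ and $0\leq\epsilon\leq\epsilon_0$ be as in \eqref{e:G}. For $\epsilon>0$ the resolvent of $P_\epsilon$ is meromorphic in $\CC$, so $\cG_\epsilon$ in \eqref{e:BS} is the weighted resolvent on all of $U$. Let $m_\epsilon(z_0)$ be the rank of the residue of $\cG_\epsilon$ at $z_0$. Then $m_0(z_0)=m(z_0)$. For $\epsilon>0$, $m_\epsilon(z_0)$ is the algebraic multiplicity of $z_0$ as an eigenvalue of $P_\epsilon$, because $e^{-\gamma|x|}$ is injective with dense range.

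\begin{lem}\label{l:mult}
For $z_0\in U$ and $0\leq\epsilon\leq\epsilon_0$,
\begin{equation}\label{e:mult}
m_\epsilon(z_0)=\frac1{2\pi i}\tr\oint_{z_0}T_\epsilon(z)^{-1}\partial_zT_\epsilon(z)\,dz,
\end{equation}
where the integral is over a small positively oriented circle around $z_0$.
\end{lem}

\begin{proof}
By the Gohberg--Sigal factorization theorem \cite{GoSi}, \cite[\S C.4]{DyZw}, near $z_0$ we can write
\[
T_\epsilon(z)=U_1(z)\Big(\pi_0+\sum_{j\geq1}(z-z_0)^j\pi_j\Big)U_2(z).
\]
Here $U_1,U_2$ are holomorphic and invertible, and the $\pi_j$ are finitely many disjoint projections with sum $I$, of finite rank for $j\geq1$. The right side of \eqref{e:mult} equals $\sum_jj\rank\pi_j$. This is also the dimension of the space $\mathcal E$ of principal parts at $z_0$ of the functions $T_\epsilon(z)^{-1}p(z)$, where $p$ is holomorphic near $z_0$ with values in $L^2$.

Since $G_\epsilon$ is holomorphic, the residue of $u(z):=\cG_\epsilon(z)p(z)=G_\epsilon(z)T_\epsilon(z)^{-1}p(z)$ depends only on this principal part. We obtain a linear map $\mathcal E\to L^2$. Its range is $\sum_j\Ran\Gamma_j$, where $\Gamma_j$ is the coefficient of $(z-z_0)^{-j}$ in $\cG_\epsilon$, $j\geq1$. It suffices to show that the map is injective and that its range is $\Ran\Gamma_1$.

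By analytic continuation from $\Re z<-\Lambda-2$, we have for $\phi\in\CIc$
\[
\cG_\epsilon(z)e^{\gamma|x|}(P_\epsilon-z)\phi=e^{-\gamma|x|}\phi=\cG_\epsilon(z)^*e^{\gamma|x|}(P_\epsilon-z)^*\phi .
\]
The first identity gives $\Gamma_{j+1}e^{\gamma|x|}\phi=\Gamma_je^{\gamma|x|}(P_\epsilon-z_0)\phi$. As the $\Gamma_j$ have finite rank, $\Ran\Gamma_{j+1}\subset\Ran\Gamma_j$, and the range of our map is $\Ran\Gamma_1$.

The second identity shows that the Laurent coefficients of $u$ satisfy
\[
\langle u_{-j-1},e^{\gamma|x|}\phi\rangle=\langle u_{-j},e^{\gamma|x|}(P_\epsilon-z_0)^*\phi\rangle,\qquad j\geq1 .
\]
If $u_{-1}=0$, then $u$ is therefore holomorphic. By \eqref{e:BS} so is $T_\epsilon^{-1}p=p+\hat Ku$, which proves injectivity.
\end{proof}

\section{Proof of convergence}\label{s:conv}

Theorem \ref{t:2} is contained in the following statement, in which $D(z_0,s):=\{z:|z-z_0|<s\}$ and eigenvalues are counted with algebraic multiplicity.

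\begin{thm}\label{t:3}
For every compact $Z\subset\Omega'$ there are $\alpha,\epsilon_1>0$ such that, for $0<\epsilon<\epsilon_1$,
\[
\sigma(P_\epsilon)\cap Z\subset\bigcup_{z_0\in\Res(P)\cap Z}D(z_0,\epsilon^\alpha),
\]
and each of these discs contains exactly $m(z_0)$ eigenvalues of $P_\epsilon$.
\end{thm}

\begin{proof}
Choose $U\Subset\Omega'$ as in \eqref{e:G} with $Z\subset U$. Let $Z'\subset U$ be a compact neighbourhood of $Z$ which contains no resonances other than those in $Z$.

1. Let $z\in U$ with $\Re z<-\Lambda-2$. Commuting $x$ twice through the resolvent shows that $\langle x\rangle^2(P+K-z)^{-1}\langle x\rangle^{-2}$ is bounded, uniformly in such $z$. By \eqref{e:Gid},
\[
G_\epsilon(z)-G_0(z)=i\epsilon\,e^{-\gamma|x|}(P_\epsilon+K-z)^{-1}x^2(P+K-z)^{-1}e^{-\gamma|x|}=\mathcal O(\epsilon).
\]

2. The family $G_\epsilon-G_0$ is holomorphic on the connected set $U$ and bounded there uniformly in $\epsilon$. We apply Hadamard's three circles theorem along finite chains of discs which start in the region of step 1. This gives $\alpha_0>0$ such that
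\[
\|T_\epsilon(z)-T_0(z)\|\leq C\epsilon^{\alpha_0},\qquad z\in Z'.
\]

3. Let $\nu\geq1$ bound the orders of the poles of $T_0^{-1}$ in $Z'$, and put $\alpha:=\alpha_0/(2\nu)$. If $z\in Z'$ lies outside the discs $D(z_0,\epsilon^\alpha)$, $z_0\in\Res(P)\cap Z$, then $\|T_0(z)^{-1}\|\leq C\epsilon^{-\alpha_0/2}$. For small $\epsilon$ we conclude that
\[
\|T_0(z)^{-1}(T_\epsilon(z)-T_0(z))\|<1
\]
at all such points. So $T_\epsilon(z)$ is invertible there, and $z$ is not an eigenvalue of $P_\epsilon$.

For small $\epsilon$ the closed discs are disjoint and contained in $Z'$, and the last inequality holds on their boundaries. By the Gohberg--Sigal--Rouch\'e theorem \cite{GoSi}, \cite[\S C.4]{DyZw}, the integral $\frac1{2\pi i}\tr\oint T^{-1}\partial_zT\,dz$ over each boundary circle has the same value for $T=T_\epsilon$ and $T=T_0$. Lemma \ref{l:mult} now gives
\[
\sum_{z\in D(z_0,\epsilon^\alpha)}m_\epsilon(z)=m(z_0).\qedhere
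\]
\end{proof}

\end{document}
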